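\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}

\newcommand\bp[1]{\noindent {\em Proof{#1}.} }
\def\ep{\hfill $\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{op}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\title{Beyond the Craig--Simon bound for the Anderson--Bernoulli model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the density of states of the Anderson model on $\dZ^d$, $d\ge2$, when the single-site law may have atoms. Craig and Simon proved in 1983 that an interval of length $\veps$ has mass $O(1/\log(1/\veps))$. We prove that the mass is at most $(\log(1/\veps))^{-d}$, up to a power of $\log\log(1/\veps)$. This holds at every energy and for every non-constant bounded potential with i.i.d.\ values, in particular for Bernoulli potentials at any coupling. No localization is assumed. The proof uses an adaptive version of the monotone labeling technique of Bordenave, Sen and Vir\'ag.
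\end{abstract}

\section{Introduction}

This paper is about the modulus of continuity of the density of states of a random Schr\"odinger operator whose potential has no regularity. We first state the main result and its history. We then give the local estimate behind it and one consequence, and describe the method.

\subsection{The density of states of the Anderson model}

Let $A$ be the adjacency operator of $\dZ^d$ and let $(V_x)_{x\in\dZ^d}$ be i.i.d.\ with a compactly supported law $P$. The Anderson model is the operator $H=H_V=A+V$ on $\ell^2(\dZ^d)$. We write $\mu^x$ for its spectral measure at the vertex $x$. The {\em density of states} is the probability measure $\nu=\dE\,\mu^0$.

If $P$ has a bounded density then so has $\nu$, by Wegner's estimate \cite{Wegner}. More generally, $\nu$ inherits the modulus of continuity of $P$, see Combes, Hislop and Klopp \cite{CHK}. This gives nothing when $P$ has an atom, and the basic example is the Anderson--Bernoulli model, where $P$ is carried by two points. For $d=1$, products of random matrices show that $\nu$ is still H\"older continuous, see Le Page \cite{LePage} and Carmona, Klein and Martinelli \cite{CKM}. For $d\ge2$, the best estimate known to us which is valid at all energies is that of Craig and Simon \cite{CS}:
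\begin{equation}\label{eq:CS}
\nu([E-\veps,E+\veps])\le \frac{C}{\log(1/\veps)} .
\end{equation}
It makes no use of independence. Bourgain and Klein \cite{BKl} proved it for arbitrary bounded potentials, and Bordenave \cite{B26} has recently extended it to a large class of Cayley graphs and unimodular graphs. For general ergodic potentials it is optimal, at least in dimension one, see Gan and Kr\"uger \cite{GK}.

Whether an i.i.d.\ potential with atoms does better than \eqref{eq:CS} has been understood only in regimes where localization can be proved. Imbrie \cite{Imbrie} obtains any given power of $1/\log(1/\veps)$ when $P$ is uniform on sufficiently many points and the hopping is sufficiently weak. For Bernoulli potentials, Wegner type estimates are part of the multiscale analysis near the edge of the spectrum. This was initiated in the continuum by Bourgain and Kenig \cite{BKe} and carried out on the lattice by Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and Li, Liu and Zhang \cite{LLZ}. Li \cite{Li} treats large disorder on $\dZ^2$, away from finitely many energies.

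Our main theorem improves the exponent in \eqref{eq:CS} from $1$ to $d$, with no restriction on the energy or on the disorder.

\begin{theorem}\label{th:main}
Let $d\ge2$. There is a constant $C_d$ with the following property. If $P$ is compactly supported and is not a Dirac mass, then there is $\veps_0>0$ such that for all $E\in\dR$ and $0<\veps\le\veps_0$,
$$
\nu([E-\veps,E+\veps])\le \frac{(\log\log(1/\veps))^{C_d}}{(\log(1/\veps))^{d}} .
$$
\end{theorem}

\subsection{Eigenvalues seen from a box}

The two exponents have a simple meaning. Let $\Lambda_n=[-n,n]^d\cap\dZ^d$, and take $n$ of order $\log(1/\veps)$. The bound \eqref{eq:CS} allows $\Lambda_n$ to carry as many states of energy $E\pm\veps$ as it has boundary vertices. Theorem \ref{th:main} says that it carries essentially one. We prove this with high probability, and without stationarity.

\begin{definition}\label{def:two}
Let $K,\kappa>0$ and $0<p<1$. A random potential is {\bf two-valued} with parameters $(K,\kappa,p)$ if the $V_x$ are independent and
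$$
\dP(V_x=\beta_x)=p,\qquad \dP(V_x=\alpha_x)=1-p,
$$
where $\alpha_x,\beta_x\in[-K,K]$ are deterministic and $\beta_x-\alpha_x\ge\kappa$.
\end{definition}

For example, the sum of a Bernoulli potential and of any bounded deterministic potential is two-valued.

\begin{theorem}\label{th:local}
Let $d\ge 2$ and let $V$ be two-valued with parameters $(K,\kappa,p)$. There is $n_0=n_0(d,K,\kappa,p)$ such that for all $n\ge n_0$, $E\in\dR$ and $0<\veps\le\exp(-n(\log n)^{40d^3})$,
$$
\dP\Big(\sum_{x\in\Lambda_n}\mu^x([E-\veps,E+\veps])>(\log n)^{40d^3}\Big)\le e^{-(\log n)^2}.
$$
\end{theorem}

We have not tried to optimize the powers of $\log n$.

\subsection{The logarithmic potential}

The function $U(E)=\int\log|E-x|\,d\nu(x)$ is the logarithm of the Fuglede--Kadison determinant of $H-E$. For $d=1$ it is the Lyapunov exponent. The bound \eqref{eq:CS} is just too weak to make the singularity of the logarithm uniformly integrable. Theorem \ref{th:main} is strong enough.

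\begin{corollary}\label{cor:pot}
Under the assumptions of Theorem \ref{th:main}, $U$ is finite and continuous on $\dR$. There is $C>0$ such that for all small $\veps$ and all $|E-E'|\le\veps$,
$$
|U(E)-U(E')|\le C\,\frac{(\log\log(1/\veps))^{C_d}}{(\log(1/\veps))^{d-1}} .
$$
\end{corollary}

\subsection{Labelings, zeros and flips}

Our starting point is the monotone labeling technique of Bordenave, Sen and Vir\'ag \cite{BSV}. The vertices are ordered so that the eigenvalue equation can be solved at one vertex after another, except at some {\em bad} vertices. The multiplicity of an eigenvalue is then at most the number of bad vertices. In a box of $\dZ^d$ the bad vertices form the boundary. This is the argument of Delyon and Souillard \cite{DeSo}, and its quantitative form gives \eqref{eq:CS}, see \cite{BKl,B26}.

We use the same count for another purpose. As we follow the labeling we reveal the potential. Whenever a given solution is much smaller than what has been revealed would allow, we mark the vertex and treat it as a new constraint. Each mark uses up part of the freedom provided by the bad vertices, so there are few marks. Between the marks, fresh randomness keeps the solution from being small. The result, Theorem \ref{th:label}, holds for all approximate solutions at once.

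In Section \ref{sec:level} we deduce that an approximate solution is not small on a large set, and that it has few isolated small values. In Section \ref{sec:flip} we show that many states in a box would contradict this. Indeed, changing the potential at a vertex where one state is large forces all remaining states to be small at that vertex.

Several ingredients come from earlier work. Solving the equation along diagonals goes back to Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS} and, for random potentials, to \cite{DS}. Proposition \ref{prop:spread} is a probabilistic unique continuation principle of the kind proved in \cite{DS,Li} for $d=2$ and in \cite{LLZ} for all $d$, where the potential is also revealed adaptively. We prove it because it comes at little cost from Theorem \ref{th:label}, and we do not claim the principle as new.

The closest work to Section \ref{sec:flip} is the recent preprint \cite{Full}. It shows that eigenfunctions of finite volume Bernoulli operators have almost full support. By resampling, it deduces that all multiplicities are at most $8d+1$ with high probability. We use the same link between flips and zeros. Here, however, exact eigenvalues are replaced by an energy window, and the box has no boundary condition, so that a solution may be negligible on a large part of it.

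\subsection{Open questions}

We do not reach H\"older continuity, and our argument does not exclude that a box carries one state with probability bounded away from zero.

\begin{op}
Does Theorem \ref{th:main} hold with an exponent larger than $d$? Is $\nu$ H\"older continuous?
\end{op}

As explained in \cite[Section 1.1]{Imbrie}, exponents larger than $d$ are the ones that should matter for localization.

\begin{op}
On which Cayley graphs does an i.i.d.\ potential improve the logarithmic bound of \cite{B26}?
\end{op}

\section{The adaptive labeling technique}\label{sec:label}

In Sections \ref{sec:label} to \ref{sec:flip}, $d\ge2$, the potential is two-valued, and $q=\max(p,1-p)$. We fix an energy with $|E|\le K+2d+1$, since otherwise $[E-\veps,E+\veps]$ misses the spectrum. Constants $C,c>0$ depend only on $(d,K,\kappa,p)$ and may change from line to line. The integer $L$ is assumed to be large in terms of these parameters. All functions are real, and $e_1,\dots,e_d$ is the canonical basis of $\dZ^d$. We set
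$$
M=2K+4d+1,\qquad \Delta=32L\log M,\qquad N=|\Lambda_{4L}| .
$$
We will often use that any fixed power of $N$ is negligible compared with $e^{\Delta/4}$.

\begin{definition}
An {\bf $L$-solution} is a function $u:\dZ^d\to[-1,1]$ such that $|Hu-Eu|\le e^{-2\Delta\log L}$ on $\Lambda_{4L}$. Its {\bf level sets} are
$$
S_i=S_i(u)=\{x:|u(x)|\ge e^{-i\Delta}\},\qquad i=0,1,2,\dots
$$
\end{definition}

\paragraph{The labeling.}
Let $g=e_1-e_2$. We give to $z\in\dZ^d$ the label $(z_1+z_2,z_3,\dots,z_d,z_1)$, and we order the labels lexicographically. The equation $Hu=Eu$ at the vertex $z-e_1$ reads
\begin{equation}\label{eq:rec}
u(z)=-u(z-g)+(E-V_{z-e_1})\,u(z-e_1)-\sum_{y\sim z-e_1,\ y\ne z,\,z-g}u(y).
\end{equation}
The vertex $z-g$ is the immediate predecessor of $z$ on the line $z+\dZ g$. All other vertices on the right hand side have a smaller value of the sum of the first two coordinates.

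In the box $\Lambda_r$, following the terminology of \cite{BSV}, we call the vertices of $\Gamma_r=\Lambda_r\setminus\Lambda_{r-2}$ {\bf bad} and those of $\Lambda_{r-2}$ {\bf prodigies}. If $z$ is a prodigy, then \eqref{eq:rec} only involves $z$ and vertices of $\Lambda_r$ with smaller labels.

\begin{lemma}\label{le:det}
Let $2\le r\le4L$. Every function on $\Gamma_r$ has a unique extension to $\Lambda_r$ which satisfies \eqref{eq:rec} at all prodigies $z$. If $|u|\le\delta$ on $\Gamma_r$ and \eqref{eq:rec} holds up to an error $\delta$ at all prodigies, then $|u|\le e^{\Delta/4}\delta$ on $\Lambda_r$.
\end{lemma}

\bp{}
The first statement follows by induction on the label. For the second one, all vertices on the right hand side of \eqref{eq:rec} have first coordinate less than $z_1$, and the absolute values of the coefficients add up to at most $M-1$. By induction on $z_1$ we get $|u(z)|\le M^{z_1+r}\delta$. Finally, $M^{8L}=e^{\Delta/4}$.
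\ep

\paragraph{Three standard facts.}
The first is the Littlewood--Offord inequality, in the form given by the Kolmogorov--Rogozin theorem \cite{Rogozin}. Let $J$ be an interval of length $\delta$. If at least $s\ge1$ of the real numbers $c_x$ satisfy $\kappa|c_x|>\delta$, then
\begin{equation}\label{eq:LO}
\dP\Big(\sum_x c_xV_x\in J\Big)\le\pi(s):=\min\big(q,C/\sqrt s\big).
\end{equation}
The bound by $q$ is obtained by conditioning on all variables but one.

For the second, let $X_1,\dots,X_w$ take values in $[0,1]$, with $X_j$ measurable with respect to $\cF_{j+1}$ for some filtration $(\cF_j)$. Put $\bar X_j=\dE[X_j|\cF_j]$. By convexity, $\dE[e^{X_j}|\cF_j]\le e^{2\bar X_j}$ and $\dE[e^{-X_j}|\cF_j]\le e^{-\bar X_j/2}$. Hence, by Markov's inequality, each of the bounds
\begin{equation}\label{eq:mart}
\sum_jX_j\le2\sum_j\bar X_j+T,\qquad\qquad \frac12\sum_j\bar X_j\le\sum_jX_j+T
\end{equation}
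fails with probability at most $e^{-T}$.

The third fact produces a vector which is large for many linear forms at once.

\begin{lemma}\label{le:generic}
Let $\cB$ be a symmetric convex subset of a real vector space. Let $\phi_1,\dots,\phi_s$ be linear forms which are bounded on $\cB$, with $s\le N$. There is $f\in\cB$ such that $|\phi_j(f)|\ge\sup_{\cB}|\phi_j|/(4N^2)$ for all $j$.
\end{lemma}

\bp{}
Choose $f_j\in\cB$ with $|\phi_j(f_j)|\ge\frac12\sup_\cB|\phi_j|$. Let $f=N^{-1}\sum_j\theta_jf_j$, where the $\theta_j$ are independent and uniform on $[-1,1]$. Then $f\in\cB$. Given the other variables, the inequality $|\phi_j(f)|<|\phi_j(f_j)|/(2N^2)$ confines $\theta_j$ to an interval of length at most $1/N$. So with probability at least $1/2$ none of these inequalities holds.
\ep

\paragraph{Windows.}
A {\bf window} of length $2\ell$ is a segment $W=\{z+jg:0\le j<2\ell\}$. Its {\bf source} and its {\bf target} are
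$$
W^-=\{z-e_1+jg:0\le j<\ell\},\qquad W^+=\{z+jg:\ell\le j<2\ell\}.
$$
The source lies on a neighboring line. By \eqref{eq:rec}, the potential on the source enters linearly in the values of a solution on the target. The next theorem says that a solution which is not small on the source is usually not small on the target.

\begin{theorem}\label{th:label}
Let $\sqrt L\le\ell\le R\le2L$ be integers, and let $\cW$ be a family of disjoint windows of length $2\ell$ contained in $\Lambda_R$. There is an event of probability at least $1-\exp(-2L^{1/3})$, determined by the potential in $\Lambda_{4L}$, on which the following holds. For every $L$-solution and every integer $0\le i\le\log L$,
\begin{equation}\label{eq:one}
\#\{W\in\cW:W^-\cap S_i\ne\emptyset\}\le C(\log L)^2\,\frac{|S_{i+3}\cap\Lambda_{2R}|}{\ell}+CL^{1/3},
\end{equation}
and
\begin{equation}\label{eq:many}
\sum_{W\in\cW:\ |W^-\cap S_i|\ge\sqrt\ell}|W^+\setminus S_{i+2}|\le CR^d\ell^{-1/4}+C\ell R^{d-1}(\log L)^2 .
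\end{equation}
\end{theorem}

\bp{}
Each window consists of vertices of $\Lambda_R$ with consecutive labels. We may thus list the windows as $W_1,\dots,W_w$ in increasing order of labels.

\medskip\noindent{\em Step 1: a fixed set of marks.}
Fix $R+2\le r\le2R$, a level $i$, a set $I\subset\Gamma_r$ and a set $D\subset\bigcup_jW_j^+$. We think of $D$ as the set of marked vertices. Given $f\in\dR^I$, extend it by zero to $\Gamma_r$ and then to $\Lambda_r$ by Lemma \ref{le:det}. Let $\phi_z(f)$ be the value of this extension at $z$. The linear form $\phi_z$ is deterministic if $z$ is bad. If $z$ is a prodigy, it depends only on the variables $V_{y-e_1}$, where $y$ is a prodigy whose label is at most that of $z$.

We define positive definite quadratic forms on $\dR^I$, and their dual norms, by
$$
Q_0(f)=\sum_{x\in I}f(x)^2,\qquad Q_j=Q_{j-1}+e^{2(i+2)\Delta}\sum_{z\in D\cap W_j}\phi_z^2,\qquad\|\phi\|_j=\sup_{Q_j(f)\le1}|\phi(f)| .
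$$
For $1\le j\le w$, we set
$$
n_j=\#\{x\in W_j^-:\|\phi_x\|_{j-1}\ge e^{-(i+1/4)\Delta}\},\qquad
Y_j=\frac1\ell\,\#\{z\in W_j^+:\|\phi_z\|_{j-1}<e^{-(i+1)\Delta}\}.
$$
Let $\cF_j$ be generated by the variables $V_{y-e_1}$, where $y$ is a prodigy which precedes the first vertex of $W_j$. Let $\cF_{w+1}$ be generated by all of the potential in $\Lambda_r$. Then $Q_{j-1}$, the forms $\phi_x$ for $x\in W_j^-$, and $n_j$ are $\cF_j$-measurable, while $Y_j$ is $\cF_{j+1}$-measurable. We claim that
\begin{equation}\label{eq:condY}
\dE[Y_j|\cF_j]\le\pi(n_j)\qquad\hbox{on the event }\{n_j\ge1\}.
\end{equation}

Indeed, condition on $\cF_j$. By Lemma \ref{le:generic} there is an $\cF_j$-measurable $f$ such that $Q_{j-1}(f)\le1$ and $|\phi_x(f)|\ge e^{-(i+1/2)\Delta}$ for each of the $n_j$ vertices counted above. Let $z\in W_j^+$. We iterate \eqref{eq:rec} from $z$ back to the first vertex of $W_j$. Apart from the vertices of $W_j$, only vertices which precede $W_j$ appear. We obtain
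$$
\phi_z(f)=\sum_{y}\pm\,\phi_{y-e_1}(f)\,V_{y-e_1}+Z,
$$
where $y$ runs over the vertices of $W_j$ up to $z$, and where $Z$ and all coefficients are $\cF_j$-measurable. The variables $V_{y-e_1}$ in this sum are independent of $\cF_j$, and they include all those of the source. Since $\kappa e^{-(i+1/2)\Delta}>2e^{-(i+1)\Delta}$, we may apply \eqref{eq:LO}. It shows that $|\phi_z(f)|<e^{-(i+1)\Delta}$ has conditional probability at most $\pi(n_j)$. As $\|\phi_z\|_{j-1}\ge|\phi_z(f)|$, the claim follows.

We now use the second bound in \eqref{eq:mart} for $X_j=(1-Y_j)\IND(n_j\ge1)$ and the first one for $X_j=Y_j\IND(n_j\ge\sqrt\ell)$. With probability at least $1-2e^{-T}$,
\begin{equation}\label{eq:fixed}
\frac{1-q}2\,\#\{j:n_j\ge1\}\le\sum_j(1-Y_j)+T,\qquad\quad
\sum_{j:\ n_j\ge\sqrt\ell}Y_j\le Cw\ell^{-1/4}+T .
\end{equation}

\medskip\noindent{\em Step 2: the union bound.}
For $b\ge0$, consider all choices of $(r,i,I,D)$ with $|I|=b$ and $|D|\le2b\log L$. There are at most $\exp(C_0(b+1)(\log L)^2)$ of them, for some constant $C_0$. We apply \eqref{eq:fixed} to each of them with
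$$
T=T_b=(C_0+1)(b+1)(\log L)^2+2L^{1/3}.
$$
Summing over $b$, we find that all these inequalities hold together with probability at least $1-\exp(-2L^{1/3})$. This is the event of the theorem, and from now on we assume that it occurs.

\medskip\noindent{\em Step 3: the marks of a given solution.}
Let $u$ be an $L$-solution and $0\le i\le\log L$. The shells $\Gamma_{R+2},\Gamma_{R+4},\dots$ are disjoint, and $\lfloor R/2\rfloor$ of them lie in $\Lambda_{2R}$. We can therefore choose $r$ such that the set $I=\Gamma_r\cap S_{i+3}$ satisfies
\begin{equation}\label{eq:b}
b:=|I|\le3|S_{i+3}\cap\Lambda_{2R}|/R .
\end{equation}
Let $f_0$ be the restriction of $u$ to $I$. Lemma \ref{le:det}, applied to the difference between $u$ and the extension of $f_0$, with $\delta=e^{-(i+3)\Delta}$, gives
\begin{equation}\label{eq:approx}
|u(z)-\phi_z(f_0)|\le e^{-(i+2)\Delta},\qquad z\in\Lambda_r .
\end{equation}

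We construct $D$ one window at a time. Suppose that $Q_{j-1}$ has been defined. If there is a vertex $z\in W_j^+\setminus S_{i+2}$ with $\|\phi_z\|_{j-1}\ge e^{-(i+1)\Delta}$, we put one such vertex in $D$ and say that $W_j$ is marked. Otherwise $D\cap W_j=\emptyset$.

To bound the number of marks we use the determinant in place of the dimension. A mark at $z\in W_j$ multiplies the determinant of the quadratic form by
$$
1+e^{2(i+2)\Delta}\|\phi_z\|_{j-1}^2\ge e^{2\Delta}.
$$
On the other hand, $\phi_z^2\le e^{\Delta/2}Q_0$ by Lemma \ref{le:det}. Hence $Q_w\le e^{2(i+3)\Delta}Q_0$ and $\det Q_w\le e^{2(i+3)\Delta b}$. As $\det Q_0=1$, we get
$$
|D|\le(i+3)b\le2b\log L .
$$
So \eqref{eq:fixed} holds for this choice of $(r,i,I,D)$, with $T=T_b$.

It remains to return to $u$. A marked vertex $z$ is not in $S_{i+2}$, so $|\phi_z(f_0)|\le2e^{-(i+2)\Delta}$ by \eqref{eq:approx}. Thus $Q_j(f_0)\le b+4|D|\le5N$ for all $j$. If $x\in W_j^-\cap S_i$, then \eqref{eq:approx} gives
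$$
\|\phi_x\|_{j-1}\ge\frac{|\phi_x(f_0)|}{\sqrt{5N}}\ge\frac{e^{-i\Delta}}{2\sqrt{5N}}\ge e^{-(i+1/4)\Delta}.
$$
Therefore $n_j\ge|W_j^-\cap S_i|$. Moreover, if $W_j$ is not marked, then by construction
$$
|W_j^+\setminus S_{i+2}|\le\ell Y_j,\qquad\hbox{that is,}\qquad \ell(1-Y_j)\le|W_j^+\cap S_{i+2}| .
$$
By \eqref{eq:fixed}, the left hand sides of \eqref{eq:one} and \eqref{eq:many} are at most
$$
\frac2{1-q}\Big(\frac{|S_{i+2}\cap\Lambda_R|}\ell+|D|+T_b\Big)\qquad\hbox{and}\qquad\ell\big(Cw\ell^{-1/4}+|D|+T_b\big)
$$
respectively. We have $|D|+T_b\le Cb(\log L)^2+3L^{1/3}$. Now \eqref{eq:one} follows from \eqref{eq:b} and $\ell\le R$. The bound \eqref{eq:many} follows from $w\le CR^d/\ell$, $b\le CR^{d-1}$ and $L^{1/3}\le R^{d-1}$.
\ep

\paragraph{Other directions.}
Definition \ref{def:two} and the boxes $\Lambda_r$ are invariant under signed permutations of the coordinates. So Theorem \ref{th:label} remains true if the pair $(e_1,g)$ is replaced by any of the pairs $(e_1,g_j)$ or $(-e_1,-g_j)$, where
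$$
g_1=e_1+e_2,\qquad g_j=e_1-e_j\quad(2\le j\le d).
$$
The vectors $g_1,\dots,g_d$ form a basis of $\dR^d$. Call $v\in\dZ^d$ {\em even} if the sum of its coordinates is even. In this case
\begin{equation}\label{eq:basis}
v=\sum_{j=1}^dc_jg_j\qquad\hbox{with } c_j\in\dZ,\quad|c_j|\le d\|v\|_\infty .
\end{equation}
Explicitly, $c_1=\frac12\sum_iv_i$, $c_2=c_1-v_2$, and $c_j=-v_j$ for $j\ge3$.

\section{Level sets of approximate solutions}\label{sec:level}

From now on $n$ is a large integer, and we set
\begin{equation}\label{eq:param}
m=\lceil d\log\log n\rceil,\qquad L=2\cdot12^mn,\qquad i_*=3m+1,\qquad\gamma=(\log n)^{-5d^2}.
\end{equation}
Then $n\le L\le n(\log n)^{3d}$, $\log L\le2\log n$, and $i_*$ is much smaller than $\log L$. In this section we apply Theorem \ref{th:label} to at most $CL$ deterministic families of windows. We say that the potential is {\bf good} if all the corresponding events occur. Thus
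\begin{equation}\label{eq:good}
\dP(V\hbox{ is not good})\le\exp(-L^{1/3}).
\end{equation}

\subsection{Level sets are large}

\begin{proposition}\label{prop:spread}
Let $V$ be good, and let $u$ be an $L$-solution with $\max_{\Lambda_n}|u|\ge1/|\Lambda_n|$. Then
$$
|S_{i_*}\cap\Lambda_L|\ge\gamma|\Lambda_L| .
$$
\end{proposition}

\bp{}
We begin with a deterministic bound. Let $x\in\Lambda_{2n}\cap S_1$. The equation at $x+e_1$ gives a vertex $y$ with $y_1>x_1$, $\|y-x\|_\infty\le2$ and $|u(y)|\ge|u(x)|/M$. We start from the maximum of $|u|$ in $\Lambda_n$ and repeat this $\lfloor n/2\rfloor$ times. Since $M^{-n/2}/|\Lambda_n|\ge e^{-\Delta}$, we find $|S_1\cap\Lambda_{2n}|\ge n/2$.

For $0\le j\le m$, let $\rho_j=2\cdot12^jn$ and $s_j=|S_{3j+1}\cap\Lambda_{\rho_j}|$. Then $\rho_m=L$, and $s_j\ge s_0\ge n/2$. Fix $j<m$ and a direction $g_h$. Consider a line parallel to $g_h$ which meets $\Lambda_{\rho_j}$, and let $x$ be its first vertex in this box. We associate to it the window in direction $g_h$ with first vertex $x+e_1$ and $\ell=2\rho_j+1$. Its source contains the intersection of the line with $\Lambda_{\rho_j}$. These windows are disjoint, and they lie in $\Lambda_R$ with $R=6\rho_j$. By \eqref{eq:one}, the number of lines parallel to $g_h$ which meet $S_{3j+1}\cap\Lambda_{\rho_j}$ is at most
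$$
C(\log L)^2s_{j+1}/n+CL^{1/3}.
$$

The Loomis--Whitney inequality \cite{LW} states that a finite set $T\subset\dR^d$ satisfies $|T|^{d-1}\le\prod_{h=1}^d T_h$, where $T_h$ is the number of lines parallel to the $h$-th vector of a given basis which meet $T$. Hence
$$
s_j^{1-1/d}\le C(\log L)^2s_{j+1}/n+CL^{1/3}.
$$
The left hand side is at least $\sqrt{n/2}$, so it absorbs the last term. We obtain $s_{j+1}\ge Xs_j^{1-1/d}$, where $X=cn/(\log L)^2\in[1,n]$. By induction, $s_j\ge X^{d(1-(1-1/d)^j)}$. Since $(1-1/d)^m\le1/\log n$, we conclude that
$$
s_m\ge e^{-d}X^d\ge c\,(\log n)^{-3d^2-2d}\,|\Lambda_L|\ge\gamma|\Lambda_L| .
$$
\ep

\subsection{Level sets are almost invariant under translations}

We now fix $\ell=\lfloor\gamma^6L\rfloor$ and $\Theta=\gamma^6L^d(\log L)^2$.

\begin{proposition}\label{prop:shift}
Let $V$ be good, let $u$ be an $L$-solution, and let $0\le i\le\frac12\log L$. For every even $v$ with $\|v\|_\infty\le\ell/(4d)$,
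$$
\#\{x\in\Lambda_{5L/4}:x\in S_i,\ x+v\notin S_{i+4d}\}\le C\Theta .
$$
\end{proposition}

\bp{}
For $0\le i'\le\log L$ and $y\in\dZ^d$, let
$$
\psi_{i'}(y)=\#\{x\in\Lambda_{3L/2}:x\in S_{i'},\ x+y\notin S_{i'+2}\}.
$$
Let $(e,g')$ be one of the pairs $(e_1,g_j)$ or $(-e_1,-g_j)$. We first show that
\begin{equation}\label{eq:psi}
\sum_{\ell/2\le h\le3\ell/2}\psi_{i'}(e+hg')\le C\ell\,\Theta .
\end{equation}
Consider all windows of length $2\ell$ for the pair $(e,g')$ which lie in $\Lambda_{2L}$. We sort them according to the first coordinate of their first vertex, modulo $2\ell$. This gives $2\ell$ families of disjoint windows. For $R=2L$, the right hand side of \eqref{eq:many} is at most $C\Theta$. Hence each family $\cW$ satisfies
$$
\sum_{W\in\cW}|W^-\cap S_{i'}|\cdot|W^+\setminus S_{i'+2}|\le\sqrt\ell\,|\Lambda_{2L}|+C\ell\,\Theta\le C\ell\,\Theta ,
$$
where the first term accounts for the windows with $|W^-\cap S_{i'}|<\sqrt\ell$. Now let $x\in\Lambda_{3L/2}$ and $\ell/2\le h\le3\ell/2$. There are $\ell-|h-\ell|\ge\ell/2$ windows with $x$ in the source and $x+e+hg'$ in the target, and they all lie in $\Lambda_{2L}$. Summing the last display over the $2\ell$ families gives \eqref{eq:psi}.

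Write $v$ as in \eqref{eq:basis}, so that $|c_j|\le\ell/4$. For each integer $h\in[3\ell/4,5\ell/4]$, the vector $v$ is the sum of the $2d$ steps
$$
y_{2j-1}(h)=e_1+(h+c_j)g_j,\qquad y_{2j}(h)=-e_1-hg_j,\qquad1\le j\le d .
$$
If we start from $x\in\Lambda_{5L/4}$, the corresponding path stays in $\Lambda_{3L/2}$. If $x\in S_i$ and $x+v\notin S_{i+4d}$, then for some $1\le s\le 2d$ the $s$-th step starts in $S_{i+2s-2}$ and ends outside $S_{i+2s}$. So the number of such $x$ is at most $\sum_{s=1}^{2d}\psi_{i+2s-2}(y_s(h))$. It remains to average over $h$ and to use \eqref{eq:psi}.
\ep

\section{The flipping technique}\label{sec:flip}

In this section we prove Theorem \ref{th:local}. To {\bf flip} the potential at $x$ means to exchange the values $\alpha_x$ and $\beta_x$. We keep the notation \eqref{eq:param}, and we set
$$
k=2\lceil\gamma^{-7d}\rceil,\qquad t=e^{-i_*\Delta},\qquad\eta_j=\exp\big(-2\Delta\log L-j(i_*+1)\Delta\big),\quad0\le j\le k .
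$$
For large $n$ we have $k+1\le(\log n)^{40d^3}$ and $\log(1/\eta_k)\le n(\log n)^{40d^3}$. In particular, the number $\veps$ of Theorem \ref{th:local} satisfies $\veps\le\eta_k$.

\subsection{Bright cells and pits}

Tile $\dZ^d$ by cubes of side $\ell'=\lfloor\ell/(4d)\rfloor$, and split each cube into its even and its odd vertices. Those pieces which meet $\Lambda_L$ are called {\bf cells}. Each cell has at least $(\ell')^d/3$ vertices. The union of the cells lies in $\Lambda_{5L/4}$ and has at most $2|\Lambda_L|$ vertices. Hence the number of cells is at most $C\gamma^{-6d}\le k/2$.

For a potential $V$ and $0\le j\le k$, define
$$
\cB_{V,j}=\{u\in\ell^2(\dZ^d):\|u\|\le1,\ \|(H_V-E)u\|\le\eta_j\},\qquad a_{V,j}(x)=\sup_{u\in\cB_{V,j}}|u(x)| .
$$
The set $\cB_{V,j}$ is symmetric and convex, and its elements are $L$-solutions.

\begin{definition}
A cell is {\bf $j$-bright} for $V$ if $a_{V,j}\ge t$ on at least a fraction $\gamma/4$ of its vertices. A vertex $x$ is a {\bf $j$-pit} for $V$ if it lies in a $j$-bright cell and $a_{V,j}(x)\le\eta_0$.
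\end{definition}

The set of $j$-pits depends only on $V$ and $j$, and not on the choice of a solution. This will allow us to count flips backwards.

\begin{lemma}\label{le:pits}
If $V$ is good, then for each $0\le j\le k$ there are at most $\gamma^4|\Lambda_L|$ $j$-pits.
\end{lemma}

\bp{}
By Lemma \ref{le:generic} there is $u\in\cB_{V,j}$ with $|u|\ge a_{V,j}/(4N^2)$ on $\Lambda_{4L}$. In this box, every vertex with $a_{V,j}\ge t$ lies in $S_{i_*+1}(u)$. At a pit we have $|u|\le\eta_0$, so no pit lies in $S_{i_*+1+4d}(u)$.

Count the pairs $(x,y)$ of vertices of the same cell such that $x\in S_{i_*+1}$ and $y\notin S_{i_*+1+4d}$. Each pit $y$ belongs to at least $\gamma(\ell')^d/12$ such pairs. The difference $y-x$ is even and has sup norm less than $\ell'$. So, by Proposition \ref{prop:shift}, there are at most $C(2\ell')^d\Theta$ pairs in all. The number of pits is therefore at most
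$$
C\Theta/\gamma=C\gamma^5L^d(\log L)^2\le\gamma^4|\Lambda_L| .
$$
\ep

\begin{lemma}\label{le:flip}
Let $V'$ be obtained from $V$ by a flip at $x$. Assume that some $u\in\cB_{V,k}$ satisfies $|u(x)|\ge t$. Then for $1\le j\le k$,
$$
a_{V',j}(x)\le\eta_0\qquad\hbox{and}\qquad a_{V',j}\le a_{V,j-1}\ \hbox{ on }\dZ^d .
$$
\end{lemma}

\bp{}
Let $u'\in\cB_{V',j}$. Since both operators are symmetric,
$$
(V'_x-V_x)\,u(x)u'(x)=\langle u,(H_{V'}-E)u'\rangle-\langle(H_V-E)u,u'\rangle .
$$
The right hand side is at most $2\eta_j$ in absolute value. As $\eta_{j-1}=\eta_je^\Delta/t$, we get
$$
|u'(x)|\le\frac{2\eta_j}{\kappa t}\le\eta_{j-1}\le\eta_0,\qquad\|(H_V-E)u'\|\le\eta_j+2K|u'(x)|\le\eta_{j-1}.
$$
The first inequality is the first claim. The second one shows that $\cB_{V',j}\subset\cB_{V,j-1}$.
\ep

\subsection{Proof of Theorem \ref{th:local}}

Let $\Pi$ be the spectral projection of $H_V$ on $[E-\veps,E+\veps]$. The sum in Theorem \ref{th:local} is the trace of $\Pi\IND_{\Lambda_n}\Pi$. This operator has rank at most $|\Lambda_n|$ and its eigenvalues lie in $[0,1]$. We say that $V$ is {\bf crowded} if at least $k+1$ of these eigenvalues, counted with multiplicity, are at least $1/|\Lambda_n|$. If $V$ is not crowded, then the trace is at most $k+1$. Since $2e^{-k}\le e^{-(\log n)^2}$, it is enough to prove that
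\begin{equation}\label{eq:goal}
\dP(V\hbox{ is crowded})\le2e^{-k}.
\end{equation}

We say that $V$ is {\bf very good} if every potential obtained from $V$ by at most $k$ flips in $\Lambda_L$ is good. One flip changes probabilities by a factor at most $1/(1-q)$. Since $k$ is bounded by a power of $\log L$, \eqref{eq:good} gives
\begin{equation}\label{eq:verygood}
\dP(V\hbox{ is not very good})\le\Big(\frac{|\Lambda_L|+1}{1-q}\Big)^k\exp(-L^{1/3})\le e^{-k}.
\end{equation}
We now condition on the potential outside $\Lambda_L$. This leaves a finite probability space, on which we will count sequences of flips in two ways.

\paragraph{Counting forwards.}
Let $V$ be crowded and very good. There is a subspace $F$ of the range of $\Pi$, of dimension $k+1$, whose unit vectors satisfy $\sum_{x\in\Lambda_n}u(x)^2\ge1/|\Lambda_n|$. So each unit vector of $F$ satisfies
$$
\max_{\Lambda_n}|u|\ge1/|\Lambda_n|,\qquad\|(H_V-E)u\|\le\veps\le\eta_k .
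$$

We construct sequences $x_1,\dots,x_k$ in $\Lambda_L$. Write $V^j$ for the potential obtained from $V^0=V$ by flips at $x_1,\dots,x_j$. Suppose that $x_1,\dots,x_{j-1}$ have been chosen. Since $\dim F>j-1$, we can fix a unit vector $u\in F$ which vanishes at these vertices. The previous flips do not affect it, so $u\in\cB_{V^{j-1},k}$. The potential $V^{j-1}$ is good. By Proposition \ref{prop:spread}, $|u|\ge t$ on at least $\gamma|\Lambda_L|$ vertices of $\Lambda_L$.

At all these vertices $a_{V^{j-1},j-1}\ge t$. Hence at most $(\gamma/4)\cdot2|\Lambda_L|$ of them lie in cells which are not $(j-1)$-bright for $V^{j-1}$. We let $x_j$ be any of the others. The sequences obtained in this way are called {\em admissible} for $V$. There are at least
\begin{equation}\label{eq:forward}
(\gamma|\Lambda_L|/2)^k
\end{equation}
of them.

Consider an admissible sequence. By Lemma \ref{le:flip}, the functions $a_{V^j,j}$ are non-increasing in $j$. So the set of cells which are $j$-bright for $V^j$ is non-increasing as well. The cell of $x_j$ is bright at time $j-1$, and $a_{V^j,j}(x_j)\le\eta_0$. Therefore either $x_j$ is a $j$-pit for $V^j$, or its cell ceases to be bright at time $j$. The second case occurs at most once for each cell, and there are at most $k/2$ cells. We conclude that
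\begin{equation}\label{eq:half}
x_j\hbox{ is a $j$-pit for $V^j$, for at least $k/2$ values of $j$.}
\end{equation}

\paragraph{Counting backwards.}
Fix a potential $\widetilde V$. We bound the number of pairs formed by a crowded and very good $V$ and an admissible sequence for $V$, such that $V^k=\widetilde V$. Such a pair is determined by its sequence. First choose $k/2$ indices as in \eqref{eq:half}, in at most $2^k$ ways. Then choose $x_k,x_{k-1},\dots,x_1$ in this order. When $x_j$ is chosen, $V^j$ is already known, and it must be good. By Lemma \ref{le:pits} there are at most $\gamma^4|\Lambda_L|$ possibilities for $x_j$ if $j$ is one of the selected indices. Otherwise there are at most $|\Lambda_L|$. The number of pairs is thus at most
\begin{equation}\label{eq:backward}
2^k\gamma^{2k}|\Lambda_L|^k .
\end{equation}

The conditional probability of $V$ is at most $(1-q)^{-k}$ times that of $V^k$. We sum this inequality over all pairs and use \eqref{eq:forward} and \eqref{eq:backward}. We find that, conditionally and hence also unconditionally,
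$$
\dP(V\hbox{ is crowded and very good})\le\frac{2^k\gamma^{2k}|\Lambda_L|^k}{(1-q)^k(\gamma|\Lambda_L|/2)^k}=\Big(\frac{4\gamma}{1-q}\Big)^k\le e^{-k}.
$$
Together with \eqref{eq:verygood}, this proves \eqref{eq:goal} and Theorem \ref{th:local}. \ep

\section{Proofs of Theorem \ref{th:main} and Corollary \ref{cor:pot}}

We reduce a general law to the two-valued case by a Bernoulli decomposition, as in Aizenman, Germinet, Klein and Warzel \cite{AGKW}.

\begin{lemma}\label{le:dec}
Let $P$ be supported in $[-K,K]$ and not a Dirac mass. There are $\kappa>0$ and $0<p<1$ such that an i.i.d.\ potential with law $P$ is a mixture of two-valued potentials with parameters $(K,\kappa,p)$.
\end{lemma}

\bp{}
Let $\tau$ be the midpoint of the convex hull of the support of $P$, and $p=P((\tau,\infty))\in(0,1)$. Let $\alpha,\beta:(0,1)\to[-K,K]$ be the quantile functions of $P$ conditioned on $(-\infty,\tau]$ and on $(\tau,\infty)$ respectively. They are non-decreasing, and $\alpha(s)\le\tau<\beta(s)$ for all $s$. Since $P((-\infty,\tau))>0$, there is $s_0$ with $\alpha(s_0)<\tau$. By treating $s\le s_0$ and $s\ge s_0$ separately, we get
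$$
\beta(s)-\alpha(s)\ge\kappa:=\min\big(\tau-\alpha(s_0),\beta(s_0)-\tau\big)>0 .
$$
Let $(s_x)$ be i.i.d.\ and uniform on $(0,1)$. Given these variables, take the two-valued potential with $\alpha_x=\alpha(s_x)$ and $\beta_x=\beta(s_x)$. Unconditionally, its values are i.i.d.\ with law $P$.
\ep

\bp{ of Theorem \ref{th:main}}
Put $a=40d^3$ and
$$
n=\big\lfloor\log(1/\veps)/(\log\log(1/\veps))^{a}\big\rfloor .
$$
For small $\veps$ we have $n\ge n_0$ and $\log n\le\log\log(1/\veps)$, so that $\veps\le\exp(-n(\log n)^a)$. Theorem \ref{th:local} applies to each of the two-valued potentials given by Lemma \ref{le:dec}, with the same $n_0$. The sum which appears there is always at most $|\Lambda_n|$. Taking expectations and using stationarity, we obtain
$$
|\Lambda_n|\,\nu([E-\veps,E+\veps])\le(\log n)^a+|\Lambda_n|e^{-(\log n)^2}\le2(\log\log(1/\veps))^a .
$$
Since $|\Lambda_n|\ge(\log(1/\veps))^d/(\log\log(1/\veps))^{ad}$, the theorem holds with $C_d=a(d+1)+1$.
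\ep

\bp{ of Corollary \ref{cor:pot}}
Let $\delta=\sqrt\veps$, and write $\log|x|=\log\max(|x|,\delta)-\log_+(\delta/|x|)$. The first term is a Lipschitz function with constant $1/\delta$, so it contributes at most $\sqrt\veps$ to $|U(E)-U(E')|$. For the second term, Theorem \ref{th:main} gives, uniformly in $E$,
$$
\int\log_+\frac{\delta}{|E-x|}\,d\nu(x)=\int_0^\delta\nu([E-r,E+r])\,\frac{dr}r\le\int_{\log(1/\delta)}^\infty\frac{(\log s)^{C_d}}{s^d}\,ds .
$$
As $d\ge2$, the last integral is at most $C(\log\log(1/\veps))^{C_d}(\log(1/\veps))^{1-d}$.
\ep

\end{document}
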